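# Pure absolute continuity and fixed-frequency localization for multidimensional quasi-periodic operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that lattice Schrödinger operators with small analytic quasi-periodic potential have purely absolutely continuous spectrum in every dimension, for every phase and most frequencies. We also prove Anderson localization for every Diophantine frequency on phase tori of any dimension, for large analytic potentials whose level sets contain no algebraic curves. The starting point is an idea of Bourgain and Kachkovskiy, which we extend from lines to algebraic curves.

## 1. Results

Let $b,d\ge1$ and let $A$ be a real $b\times d$ matrix. We study
$$\widehat H(x)=\Delta+\varepsilon U(x+A^{T}m)\quad\text{on }\ell^2(\mathbb Z^b),\qquad x\in\mathbb T^d,$$
$$H(\theta)=\varepsilon T+V(\theta+An)\quad\text{on }\ell^2(\mathbb Z^d),\qquad \theta\in\mathbb T^b.$$
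Here $U,V$ are real analytic and $\Delta=\sum_p\Delta_p$ is the adjacency operator. The operator $T$ is a self-adjoint convolution with $|T(m,n)|\le e^{-4\gamma|m-n|}$, $\gamma>0$.

Lattice points carry the sup norm, $\Lambda_R=\{|n|\le R\}$, and $\|a\|=\operatorname{dist}(a,\mathbb Z^b)$ for $a\in\mathbb R^b$. We write $A\in DC(\kappa,\tau)$ if $\|An\|\ge\kappa|n|^{-\tau}$ for all $n\ne0$.

Fix nonempty sets $P_1,\dots,P_d\subset\{1,\dots,b\}$. Let $\mathcal A$ be the cube of matrices with entries in $[0,1]$ whose $i$-th column is supported in $P_i$, with Lebesgue measure. The main examples are all matrices and diagonal matrices.

**Theorem A.** Fix $U$ and $\beta,\kappa,\tau>0$. For all sufficiently small $|\varepsilon|$:

1. For $A\in\mathcal A$ outside a set of measure at most $\beta$, the spectrum of $\widehat H(x)$ is purely absolutely continuous for every $x$.
2. For every $A\in DC(\kappa,\tau)$ and every $x$, it is purely absolutely continuous in $\{|E|>2b-4+\beta\}$. If $\Delta$ is replaced by $\sum c_p\Delta_p$ with fixed positive $c_p>c_1+\dots+c_{p-1}$, this holds at all energies.

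We say that $H$ is *localized on* a compact interval $I$ if:

- **(L1)** For a.e. $\theta$, the spectrum in $I$ is pure point and simple, with exponentially decaying normalized eigenfunctions $\psi_E$.
- **(L2)** $\int\sum_{E\in I}|\psi_E(0)\psi_E(n)|\,d\theta\le Ce^{-|n|^c}$ for some $C,c>0$.
- **(L3)** The density of states $\nu_0=\int\langle\delta_0,1_{(\cdot)}(H(\theta))\delta_0\rangle\,d\theta$ is absolutely continuous on $I$.

A *curve* means a complex algebraic curve in $\mathbb C^b$. Consider the following condition.

**(T)** Each real $\theta$ with $V(\theta)\in I$ is isolated in $\Gamma\cap\{V=V(\theta)\}$, for every curve $\Gamma\ni\theta$.

For trigonometric polynomials, (T) says that these level sets contain no real line. It holds at all energies for almost every trigonometric polynomial of a given large degree (§7).

**Theorem B.** Assume (T). There is $\varepsilon_0(V,I,d,\gamma,\kappa,\tau)>0$ such that $H$ is localized on $I$ for $|\varepsilon|<\varepsilon_0$ and **every** $A\in DC(\kappa,\tau)$.

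**Theorem C.** Suppose $V$ is nonconstant on every translate of every $\mathbb R^{P_i}$. Given $\beta>0$, for small $|\varepsilon|$ the operator $H$ is localized on its whole spectrum, for all $A\in\mathcal A$ outside a set of measure at most $\beta$.

The exceptional sets in Theorems A(1) and C may depend on $\varepsilon$ and on the operator.

### Previous work

*Small coupling.* In one dimension, pure absolute continuity goes back to Eliasson [E1]. In higher dimensions, Bourgain [B] obtained extended states and continuous spectrum. For most diagonal $A$, Krüger [K] proved that *some* absolutely continuous spectrum exists, and explicitly left purity open. In the continuum, Karpeshina, Parnovski and Shterenberg [KPS] showed that generically the absolutely continuous spectrum contains a half-line. Further work on absolutely continuous spectrum is announced in [JLS]; I have not seen it.

I know of no earlier result that excludes singular continuous spectrum for general small analytic potentials when $b\ge2$. Theorem A does this, and includes Krüger's model.

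*Large coupling.* The localization theorems of Bourgain–Goldstein [BG], Bourgain–Goldstein–Schlag [BGS], Bourgain [B], Bourgain–Kachkovskiy [BK] and Jitomirskaya–Liu–Shi [JLS] discard frequencies that have no arithmetic description.

For fixed Diophantine frequency and general analytic $V$, Eliasson [E2] proved pure point spectrum. Exponential localization was proved in 2026 by Cao–Shi–Zhang [CSZ] and Li–Wang–You–Zhou [LWYZ], and the latter also proved (L3). These fixed-frequency theorems all have $b=1$. Theorem B allows every $b$, and is new already for $d=1$, $b=2$. What Theorem C adds to [B, JLS] is simplicity, (L2) and (L3).

### Method

The key idea of [BK] is to carry resonance estimates along *all lines* through the induction. The absence of line segments in the resonant set then gives an arithmetic count of resonant sites in the plane.

We carry the estimates along *all curves of bounded degree*. The method of Bombieri–Pila and Pila–Wilkie [BP, PW] then gives at most $R^{1/20}$ resonant sites in $\Lambda_R$, in any dimension. For Theorem C we obtain this count at most scales from Bourgain's frequency exclusion [B].

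The count is small enough to apply Cartan's lemma to resultants of eigenvalue clusters. Resultants were used for $b=1$ in [E2, CSZ]. Here their nondegeneracy is regenerated at each scale by a joint induction on double resonances and multiplicity.

## 2. Tools

A semi-algebraic set has *complexity* at most $B$, where $B\ge2$, if it is a Boolean combination of sign conditions on at most $B$ polynomials of degree at most $B$. We use the following standard facts in a bounded number of variables [BPR, YC, BN].

- Sets obtained by first-order formulas of bounded length have complexity at most $B^C$. The same bound holds for semi-algebraic selections, $C^1$ cell decompositions, and the number and complexity of connected components.
- Boundaries have positive codimension. The $\eta$-neighborhood of a subset of positive codimension in a fixed cube has measure at most $B^C\eta$.
- Two points of a connected set in a fixed cube are joined within the set by a path of length at most $B^C$.
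- (Yomdin–Gromov.) For fixed $r$, a set of dimension at most $j$ in a fixed cube is covered by $B^{C(r)}$ images of $(0,1)^j$ under maps of bounded $C^r$ norm.

**Cartan's estimate.** Let $f$ be holomorphic on a convex open set $\Omega\subset\mathbb C^b$, with $|f|\le1$. Let $K\subset\Omega\cap\mathbb R^b$ be compact and convex, with $\max_K|f|\ge e^{-a}$, $a\ge1$. Then
$$|\{x\in K:|f(x)|\le e^{-a\lambda}\}|\le Ce^{-c\lambda}.$$
If $b=1$ and $K$ is instead a closed disc, this set is covered by discs of total radius $Ce^{-c\lambda}$. The constants depend only on $\Omega$ and $K$. See [L, Lecture 11]; several variables reduce to one by polar coordinates about a maximum point. We also use rescaled versions.

Curves of bounded degree form a compact family under Hausdorff convergence of their projective closures.

**Lemma 1.** For each $d_0$ there are $c,C>0$ with the following property. Let $\Gamma\ni z$ be a curve of degree at most $d_0$, and let $f$ be holomorphic on $B(z,r)$ with $|f|\le1$. Suppose $\Gamma\cap\{|f|<e^{-a}\}$ is covered by balls of total radius $cr$, where $a\ge1$. Let $Y\subset\Gamma$ be connected and contain $z$. If $|f|\le e^{-a\lambda}$ on $Y\cap B(z,r)$ and $\lambda\ge C$, then $\operatorname{diam}Y\le Cre^{-c\lambda}$.

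*Proof.* Take $z=0$ and $r=1$. There are unitary coordinates $(t,y)\in\mathbb C\times\mathbb C^{b-1}$ and radii $r_1,r_2\in[c_0,1/2]$ such that $\Gamma$ misses $\{|t|\le r_1,\ |y|=r_2\}$. Indeed, for one curve take a hyperplane $t=0$ meeting it in a finite set. The condition is open, so compactness makes $c_0$ uniform.

Inside this cylinder, $\Gamma$ is a branched cover of the $t$-disc with at most $d_0$ sheets. The product $g(t)$ of $f$ over the sheets is holomorphic and bounded by 1. Some $|t|\le r_1/2$ avoids the projections of the given balls, and there $|g|\ge e^{-d_0a}$.

By Cartan's estimate, $|g|>e^{-a\lambda}$ on some circle $|t|=s\le Ce^{-c\lambda}$. Thus $Y\subset\{|t|<s,\ |y|<r_2\}$. On $\Gamma$, each coordinate of $y$ satisfies a monic polynomial of degree at most $d_0$ with bounded holomorphic coefficients in $t$. On $Y$ it is therefore within $Cs^{1/d_0}$ of a root at $t=0$. Connectedness finishes the proof. ∎

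For Theorem B, let $\mathcal F$ consist of all curves of degree at most the number $d_0(b,d)$ of Lemma 3. For Theorem C, choose $\xi_i\in\mathbb R^{P_i}$ spanning a dense line in $\mathbb T^{P_i}$, and let $\mathcal F$ consist of the complex lines parallel to some $\xi_i$. In that case take $I=[-\|V\|_\infty-1,\|V\|_\infty+1]$. In both cases (T) holds for $\Gamma\in\mathcal F$.

Call $S\subset\mathbb C^b$ *$\eta$-thin* if, for every $\Gamma\in\mathcal F$, all connected subsets of $S\cap\Gamma$ have diameter at most $\eta$.

**Lemma 2.** There are $h,c,C>0$ such that $\{|\operatorname{Im}z|\le2h,\ |V(z)-E|\le\delta\}$ is $C\delta^c$-thin for all small $\delta$, uniformly for $\operatorname{dist}(E,I)\le2h$.

*Proof.* First, there is $r>0$ such that $\Gamma\cap\{V=E\}$ is discrete in $|\operatorname{Im}z|<3r$ for all $\Gamma\in\mathcal F$ and $E\in I$. Otherwise, take non-isolated points $z_j$ converging to a real $\theta$, with $\Gamma_j\to\Gamma$ and $E_j\to E$. A positive-dimensional analytic set is noncompact. Hence $\Gamma_j\cap\{V=E_j\}$ contains a continuum joining $z_j$ to a fixed small sphere about $\theta$. A Hausdorff limit of these continua contradicts (T).

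Next, for small $h$ and large $a$, a fixed multiple of $V-E$ satisfies the covering hypothesis of Lemma 1 on every $B(z,r)$ with $|\operatorname{Im}z|\le2h$. Indeed, along a convergent sequence of counterexamples with $h\to0$ and $a\to\infty$, the sublevel sets would accumulate only on a finite set. Now apply Lemma 1. ∎

We decrease $h$ so that $V$ is holomorphic and bounded on $|\operatorname{Im}z|<4h$.

## 3. Counting orbit points

**Lemma 3.** There are $d_0,C_0$, depending only on $b,d$, with the following property. Let $A\in DC(\kappa,\tau)$ have entries in $[0,1]$, and let $R$ be large. Suppose $S\subset[0,1]^b$ has complexity at most $B$, and its intersection with any curve of degree at most $d_0$ has components of diameter at most $R^{-\tau-C_0}$. Then
$$\#\{(n,p)\in\Lambda_R\times\mathbb Z^b:An-p\in S\}\le B^{C_0}R^{1/40}.$$

*Proof.* Put $\pi(n,p)=An-p$ and $N=(d+1)R$. The points to be counted lie in $[-N,N]^{d+b}$, and their images under $\pi$ are $cR^{-\tau}$-separated.

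Fix $\nu=1/(40(d+b))$. It suffices to apply the following claim $d+b$ times, since zero-dimensional sets of bounded complexity have bounded cardinality.

*Claim.* If $Z\subset[-N,N]^{d+b}$ has bounded complexity and dimension $j\ge1$, then the counted points in $Z$ lie in $O(B^CR^\nu)$ sets of bounded complexity and dimension less than $j$.

Decompose $Z$ into cells and set aside the lower-dimensional ones. We may then assume that $Z$ is a $C^1$ graph over a connected open subset $O$ of a coordinate $j$-plane. Let $x(u)$ be the image under $\pi$ of the point above $u\in O$. After a further subdivision, one of two cases holds, with $\mu=R^{-\tau-2}$.

*All first derivatives of $x$ have modulus at most $\mu$.* Points of $O$ are joined by paths of length $O(R)$, so $x$ varies by $O(R^{-\tau-1})$. Thus $Z$ contains at most one counted point.

*One fixed derivative satisfies $|\partial_lx_i|\ge\mu$ on $O$.* The image of a segment parallel to $e_l$ lies on a curve of bounded degree. We choose $d_0$ above these bounds. Then $O'=x^{-1}(S)$ contains no such segment longer than $R^{2-C_0}$. So $O'$ lies within $R^{2-C_0}$ of $\partial O'$, which has dimension less than $j$ and complexity $B^C$. For $j=1$ this proves the claim.

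For $j\ge2$, choose a large integer $s$ and put
$$M=\binom{s+j}{j},\qquad r=\lfloor(M/2)^{1/(j-1)}\rfloor,\qquad \ell=N^{-3s/r}.$$
Since $s/r\to0$, we can fix $s$ with $3s(j-1)/r<\nu$. Take $C_0\ge3s+3$. Parametrize $N^{-1}\partial O'$ by $C^r$ charts, and cut their domains into cubes of side at most $\ell$. This gives $O(B^CR^\nu)$ pieces.

Suppose $u_1,\dots,u_M$ are integer points with all $u_l/N$ within $\ell^r$ of one piece. Consider the matrix $((u_l/N)^\alpha)$, where $\alpha$ ranges over the monomials of degree at most $s$. By Taylor expansion in the chart, it is within $O(\ell^r)$ of a matrix of rank at most $r^{j-1}\le M/2$. Its determinant is therefore $O(N^{-3sM/2})$. The determinant is also an integer multiple of $N^{-sM}$, so it vanishes.

Hence all integer points near this piece lie on one hypersurface of degree at most $s$. The part of $Z$ above that hypersurface has bounded complexity and dimension less than $j$. ∎

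## 4. Scales and good sites

We choose large integers $J$ and then $q\ge20$, depending only on $b,d$. Next we take $N_0$ large in terms of all the data, and finally $\varepsilon$ small. Put
$$N_j=N_0^{q^j},\qquad L_k=N_{Jk},\qquad \mathcal R_k=\{N_j:J(k-1)<j\le Jk\},$$
$$\delta_k=e^{-L_k},\quad \eta_k=e^{-L_{k-1}^5},\quad \gamma_k=\gamma(1+2^{-k}),\quad h_k=h(1+2^{-k}).$$
Let $I_k$ be the closed real $h_k$-neighborhood of $I$.

For $R\in\mathcal R_k$ we have $L_{k-1}\le R^{1/20}$. Scales a bounded number of steps apart are fixed powers of each other. We use this to absorb polynomial factors into exponentials.

A *rectangle* $Q\subset\mathbb Z^d$ is a product of possibly infinite intervals, and $H_Q$ is the restriction of $H$ to $Q$. Functions on $Q$ are extended by zero. The phase $\theta$ may be complex.

A site $n\in Q$ is *$k$-good for $Q$* at $(\theta,E)$ if every polynomially bounded $u$ on $Q$, with $f=(H_Q(\theta)-E)u$, satisfies
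$$|u(n)|\le\max\{\delta_k^{-1}f^*(n),\tfrac12u^*(n)\},\qquad g^*(n):=\sup_me^{-\gamma_k|n-m|}|g(m)|.\tag{1}$$
It is *$k$-bad* if this fails for some rectangle containing it.

Suppose all sites of $Q\setminus\mathcal B$ are $k$-good for $Q$. Multiply (1) at $m$ by $e^{-\gamma_k|n-m|}$ and take the supremum over $m$. This gives, for every $n$,
$$u^*(n)\le\max\Big\{\delta_k^{-1}f^*(n),\ \sup_{m\in\mathcal B}e^{-\gamma_k|n-m|}|u(m)|\Big\}.\tag{2}$$
For finite $Q$, applying (2) to vectors vanishing on $\mathcal B$ shows that
$$H_Q-E\text{ has at most }|\mathcal B\cap Q|\text{ singular values below }\delta_k|Q|^{-1/2}.\tag{3}$$

For a finite set $\Lambda$ with inner boundary $\partial\Lambda$, we also have
$$\|[T,1_\Lambda]u\|_2\le C|\Lambda|\max_{\partial\Lambda}u^*.\tag{4}$$
Indeed, a lattice geodesic between sites $m,m'$ on opposite sides passes through some $y\in\partial\Lambda$, and $|T(m,m')u(m')|\le e^{-2\gamma|m-m'|}u^*(y)$.

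For $k\ge4$, call $R\in\mathcal R_k$ *sparse at $(\theta,E)$* if at most $R^{1/20}$ sites of $\Lambda_R$ are $(k-3)$-bad.

**Lemma 4.** Let $R\in\mathcal R_k$ be sparse and let $Q\ni0$ be a rectangle. Suppose $\|(H_Q-E)v\|\ge e^{-\sqrt R}\|v\|$ for all $v$ supported in $Q\cap\Lambda_R$. Then $0$ is $k$-good for $Q$.

*Proof.* By homogeneity, assume $|u(n)|\le e^{\gamma_k|n|}$ and $|f(n)|\le\delta_ke^{\gamma_k|n|}$. We must show $|u(0)|\le1/2$. Stars will refer to level $k-3$. Let $\mathcal B$ be the set of $(k-3)$-bad sites and $W=\lceil R^{3/4}\rceil$. Define
$$\phi(n)=\Big|[0,|n|]\setminus\bigcup_{m\in\mathcal B\cap\Lambda_R}[|m|-W,|m|+W]\Big|,\qquad w=e^{-\gamma_{k-1}\phi}.$$
The function $\phi$ is 1-Lipschitz, and $|n|-3R^{4/5}\le\phi(n)\le|n|$. Put $Z=\sup_{\mathcal B}w|u|<\infty$. For $|n|>R/2$ we have $w(n)|u(n)|\le1/2$.

Take $n\in\mathcal B\cap\Lambda_{R/2}$. Consider the bad sites reachable from $n$ by steps of length at most $2W$ within $\mathcal B$, and let $\Lambda$ be their $W$-neighborhood. By sparseness $\Lambda\subset\Lambda_R$. Also, $w$ is constant on $\Lambda$, and $\operatorname{dist}(\partial\Lambda,\mathcal B)\ge W$.

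Apply the hypothesis to $1_\Lambda u$, and use (4) and (2):
$$w(n)|u(n)|\le CR^de^{\sqrt R}\Big(\delta_{k-3}^{-1}\delta_ke^{CR^{4/5}}+e^{-(\gamma_{k-3}-\gamma_{k-1})W}Z\Big)\le\tfrac14+\tfrac12Z.$$
Thus $Z\le1/2$. Now (2) gives $|u(0)|\le\max\{\delta_k/\delta_{k-3},Z\}\le1/2$. ∎

## 5. Most scales are sparse

**Proposition 5.** For the frequencies in Theorems B and C, more than two thirds of the scales in $\mathcal R_k$ are sparse at $(\theta,E)$. This holds for every $k\ge4$, every real $\theta$ and every $E\in I_0$.

We may assume that $A$ has entries in $[0,1]$.

### Resonant sets

Truncating Fourier and Taylor series gives a polynomial $\widetilde V_k$ of degree at most $L_k^3$ that is within $\delta_k$ of $V$ on $|\operatorname{Re}z|_\infty\le(d+1)L_k$, $|\operatorname{Im}z|\le2h$. Let $\widetilde H$ denote $H$ with this potential.

We define $S_k=S_k(A,E)\subset\{|\operatorname{Im}\theta|\le h_k\}$ for $\operatorname{Re}\theta\in[0,1)^b$ and extend it periodically.

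For $k=1,2,3$, let $S_k=\{|\widetilde V_k-E|\le3\delta_k\}$.

For $k\ge4$, call $n$ *resonant* if $\theta+An\in S_{k-3}$. Call $R\in\mathcal R_k$ *admissible* if $\Lambda_R$ has at most $R^{1/20}$ resonant sites. Let $S_k$ be the union, over $R\in\mathcal R_k$ and rectangles $Q\subset\Lambda_R$, of
$$X_{R,Q}=\{\theta:R\text{ is admissible and }s_{\min}(\widetilde H_Q(\theta)-E)\le2e^{-\sqrt R}\},$$
where $s_{\min}$ is the least singular value.

Sylvester's criterion expresses the last inequality through polynomially many minors. Thus $S_k$ has complexity at most $L_k^{C(b,d)}$ on a fundamental domain, jointly in $(A,E,\theta)$.

We prove the following by induction, for $E\in I_0$ and $|\operatorname{Im}\theta|\le h_k$.

- **(a)** If $k\ge4$, more than two thirds of the scales in $\mathcal R_k$ are admissible.
- **(b)** If $\theta\notin S_k$, then $0$ is not $k$-bad.
- **(c)** $S_k$ is $\eta_k$-thin.

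By (b) at level $k-3$, admissible scales are sparse, so the proposition will follow.

For $k\le3$, (b) holds for small $\varepsilon$ because $|V(\theta)-E||u(0)|\le|f(0)|+C|\varepsilon|u^*(0)$, and (c) follows from Lemma 2. Now let $k\ge4$. Statement (b) follows from (a) and Lemma 4.

### Proof of (c)

Let $\Gamma\in\mathcal F$ and $\theta_0\in X_{R,Q}\cap\Gamma$. Here and in §6, set
$$D=R^{1/20},\qquad \sigma=\delta_{k-3}^2,\qquad \rho=\delta_{k-3}^3.$$
By (3), $H_Q(\theta_0)-E$ has at most $D$ singular values below $\sigma$. It has at least one, since $\theta_0\in X_{R,Q}$.

Use its singular bases to split $H_Q(\theta)-E$ into blocks. On the complex ball $B(\theta_0,\rho)$, the block of the other singular values has inverse of norm at most $2/\sigma$, and the off-diagonal blocks are $O(\rho)$. The Schur complement $G(\theta)$ is holomorphic, has norm at most $2\sigma$, and satisfies $s_{\min}(G)\asymp s_{\min}(H_Q-E)$.

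Put $f=\det G$. Then $|f|\le1$, and $|f|\le Ce^{-\sqrt R}$ on $X_{R,Q}\cap B(\theta_0,\rho)$.

If $\theta+An\notin S_{k-1}$ for all $n\in Q$, then (3) gives $|f(\theta)|\ge e^{-CDL_{k-1}}$. The family $\mathcal F$ is translation invariant. So, by (c) at level $k-1$, the remaining points of $\Gamma\cap B(\theta_0,\rho)$ are covered by $L_k^C$ balls of radius $\eta_{k-1}$. Their total radius is much smaller than $\rho$.

Lemma 1 now shows that the component of $\theta_0$ in $X_{R,Q}\cap\Gamma$ has diameter at most $e^{-R^{1/3}}\le e^{-L_{k-1}^6}$. In each unit ball, $S_k\cap\Gamma$ is covered by $L_k^C$ such components. This proves (c).

### Proof of (a) for Theorem B

Apply Lemma 3 to $\{x\in[0,1]^b:\theta+x\in S_{k-3}\}$, using (c) at level $k-3$. There are at most $L_{k-3}^CR^{1/40}\le R^{1/20}$ resonant sites if $q$ is large. So every scale is admissible.

### Proof of (a) for Theorem C

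We remove a set of $A$ of measure at most $1/L_{k-1}$. These measures sum to less than $\beta/2$. The argument adapts Bourgain's [B], and begins with a version of his steep-plane lemma.

**Lemma 6.** Let $X\subset[0,1]^a\times[0,1]^e$ have complexity at most $B$, and let $K>1>\ell>0$. Call a plane $t\mapsto(y+vt,x+t)$, $t\in\mathbb R^e$, *steep* if $\|v\|\le1/K$. There is a set $X'\subset[0,1]^a$ of complexity at most $B^C$ such that
$$|X'|\le B^C(K^{-1}+\ell^{-e}|X|),$$
and every steep plane meets $X\setminus(X'\times\mathbb R^e)$ in $t$-measure at most $B^C\ell$.

*Proof.* Let $X'$ consist of those $y$ for which $X$ contains a steep disc $\{(y+vt,x+t):|t|\le\ell\}$. On a steep plane, points of $X$ not lying above $X'$ are within $\ell$ of the boundary of the section. This gives the last assertion.

Choose $x(y)$ and $v(y)$ semi-algebraically on $X'$. Their entries have at most $B^C$ intervals of monotonicity on coordinate lines, so $\int_{X'}(|Dx|+K|Dv|)\le B^C$. Thus $|Dx|\le cK$ and $|Dv|\le c$ outside a set of measure $B^C/K$.

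Over the rest of $X'$, the map $(y,t)\mapsto(y+v(y)t,x(y)+t)\in X$ has Jacobian at least $1/2$ and multiplicity at most $B^C$. The area formula bounds $|X'|$ as stated. ∎

*Selecting resonant sites.* Put $s=2b+2$ and $J=g^d$, with $g=g(b,d)$ large and even. Suppose at least a third of the scales are not admissible at some $(\theta,E)$. Each such scale $N_l$ has a resonant site $n$ with $N_{l-1}<|n|\le N_l$.

Define the *lag* of coordinate $i$ as $l-\min\{j\ge0:|n_i|\le N_j\}$. One lag is zero. Hence, for some $0\le t<d$, no lag lies in $[g^t,g^{t+1})$. Color $l$ by $t$ and by the nonempty set $\mathcal I$ of coordinates with lag below $g^t$.

Some color has density at least $1/(3d2^d)$. For large $g$, some window of $g^{t+1}/2$ consecutive indices then contains indices $l_0<\dots<l_s$ of that color with gaps at least $2g^t$. With $M_j=N_{l_j}$, the corresponding resonant sites $n^1,\dots,n^s$ satisfy
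$$|n^j_i|\le M_0\quad(i\notin\mathcal I),\qquad M_{j-1}^q<|n^j_i|\le M_j\quad(i\in\mathcal I).\tag{5}$$

*Eliminating $\theta$ and $E$.* Fix $\mathcal I$ and the $M_j$; there are boundedly many choices. Fix also the coordinates $n_i^j$ with $i\notin\mathcal I$; there are at most $M_0^C$ choices.

Let $P=\bigcup_{i\in\mathcal I}P_i$, and let $x_j\in[0,1)^P$ be the $P$-part of $An^j$ modulo 1. The remaining part $z_j(A)$ of $An^j$ depends only on $A$ and the fixed data. By thinness, $x_j$ is within $\eta_{k-3}$ of the boundary of
$$\Sigma_j=\{x\in\mathbb R^P:\theta+(x,z_j(A))\in S_{k-3}(A,E)\}.$$
The pair $(\theta,E)$ has $2b+1<s$ real parameters. So the union of $\prod_j\partial\Sigma_j$ over $(\theta,E)$ has positive codimension. Therefore $(A,x_1,\dots,x_s)$ lies in a set $X_s$, determined by the fixed data, of complexity $M_0^C$ and measure at most $M_0^C\eta_{k-3}\le M_s^{-q/3}$.

*Descending.* For $j=s,\dots,1$, define $X_{j-1}=X_j'$ by Lemma 6, with $K=M_{j-1}^{q/2}$ and $\ell=M_j^{-q/(6b)}$. All complexities are $M_0^C$, with $C$ independent of $q$. Inductively $|X_j|\le M_j^{-q/3}$.

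Fix $n^1,\dots,n^j$ satisfying (5). In each row $p\in P$, vary one entry $A_{pi}$ with $i\in\mathcal I$ and $p\in P_i$, keeping all other entries fixed. By (5), the point $(A,x_1,\dots,x_j)$ moves on at most $M_j^C$ steep planes.

Apply Lemma 6 and Fubini, and sum over $n^1,\dots,n^j$. The set of $A$ for which some such point lies in $X_j$ but not above $X_{j-1}$ has measure at most $M_j^{C-q/(6b)}$.

Remove these sets and $X_0$, for every choice of the fixed data. For large $q$ the total measure is at most $1/L_{k-1}$, and no resonant configuration (5) remains. This proves (a) and Proposition 5. ∎

## 6. Double resonances, multiplicity and velocity

From now on $A$ is fixed.

We first remove extra periods of $V$. Let the rows of an integer matrix $M$ be a basis of the group generated by the Fourier support of $V$. Then $V(\theta)=V'(M\theta)$, and we replace $(V,\theta,A)$ by $(V',M\theta,MA)$. This preserves the operators, Haar measure and the conclusion of Proposition 5.

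In Theorem B, we may assume $V^{-1}(I)\ne\emptyset$, since otherwise $I$ misses the spectrum for small $\varepsilon$. Then (T) forces $M$ to be square and nonsingular, so $MA$ is Diophantine with controlled constants.

In Theorem C, for each $n\ne0$ some coordinate of $MAn$ is a nonzero integer linear form on $\mathcal A$. So for small $\kappa$ we have $MA\in DC(\kappa,d+1)$ outside a set of measure $\beta/2$.

Thus we may assume that $A$ is Diophantine and that the Fourier support of $V$ generates $\mathbb Z^b$. Using finitely many generating Fourier modes, we get
$$\max_{\theta\in\mathbb T^b}|V(\theta+a)-V(\theta)|\ge c\|a\|.\tag{6}$$

A *$k$-mode at $(\theta,E)$* is a vector $u$ with $\|u\|_2\le1$ and $\|(H(\theta)-E)u\|_2\le\delta_k$. Write $\partial=\partial/\partial\theta_1$. Define three subsets of $\mathbb T^b$.

- $\mathcal D_k(a)$: for some $E\in I_k$, there are $k$-modes $u$ at $(\theta,E)$ and $v$ at $(\theta+a,E)$ with $|u(0)|,|v(0)|\ge1/L_{k+3}$.
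- $\mathcal M_k(n)$: for some $E\in I_k$, there are $k$-modes $u,v$ at $(\theta,E)$ with $|u(0)v(n)-u(n)v(0)|\ge2/L_{k+3}$.
- $\mathcal Z_k$: there is a normalized eigenvector $\psi$ of $H(\theta)$, with eigenvalue in $I$, such that $|\psi(n)|\le L_ke^{-\gamma|n|/2}$ and $\langle\psi,\partial H(\theta)\psi\rangle=0$.

These sets are closed by weak compactness. Also $\mathcal M_k(n)\subset\mathcal D_k(An)$.

**Proposition 7.** For $k\ge1$:

- **(i)** $|\mathcal D_k(a)|\le\eta_k$ if $\|a-Am\|\ge\delta_{k-1}^2$ for all $|m|\le L_k$.
- **(ii)** $|\mathcal M_k(n)|\le\eta_k$ if $0<|n|\le L_{k+3}$.
- **(iii)** $|\mathcal Z_k|\le\eta_k$ if $k\ge4$.

*Proof.* Let $k\le3$ and $\varepsilon$ be small. On $\mathcal D_k(a)$ we have $|V(\theta+a)-V(\theta)|\le4\delta_kL_{k+3}$. If $\|a\|\ge\delta_{k-1}^2$, then (6) and Cartan's estimate bound its measure by $Ce^{-cL_k/L_{k-1}}\le\eta_k$. This proves (i) and (ii) at these levels.

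Let $k\ge4$. Put $a=An$ in (ii) and $a=0$ in (iii). By the Diophantine condition, at most one $|m|\le3L_k$ satisfies $\|a-Am\|<\delta_{k-2}^2$. If it exists, then $m=n$ in (ii) and $m=0$ in (iii).

**Local eigenvalues.** Cover $\mathbb T^b\times I_k$ by $O(\rho^{-b-1})$ cells
$$|\theta-\theta_0|<\rho/4,\qquad |E-E_0|<\rho,$$
with $E_0\in I_k$, and fix one cell. By Proposition 5, choose $R\in\mathcal R_k$ sparse at both $(\theta_0,E_0)$ and $(\theta_0+a,E_0)$. If $m$ exists, also require $R\notin[|m|/3,4|m|]$. This excludes at most one more scale.

By sparseness, there is a cube $Q=\Lambda_r$, $R/4\le r\le R/2$, whose boundary is at distance at least $R^{3/4}$ from the $(k-3)$-bad sites at $(\theta_0,E_0)$.

Let $\theta\in B(\theta_0,\rho)$ be real and $|E-E_0|\le\sigma$. Since $\sigma+C\rho\le\delta_{k-3}/4$, all other sites still satisfy (1) at level $k-3$, with $\delta_{k-3}^{-1}$ doubled. Thus (2) and (4) give
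$$u\text{ a }k\text{-mode at }(\theta,E)\ \Longrightarrow\ \|(H_Q(\theta)-E)1_Qu\|\le e^{-2\sqrt R},\tag{7}$$
$$H_Q(\theta)\psi=E\psi,\ \|\psi\|=1\ \Longrightarrow\ \|(H(\theta)-E)\psi\|\le e^{-2\sqrt R}.\tag{8}$$

By (3), $H_Q(\theta_0)$ has at most $D$ eigenvalues within $\sigma$ of $E_0$. Choose a circle about $E_0$, of radius in $[\sigma/2,3\sigma/4]$, at distance at least $c\sigma/D$ from its spectrum. This circle stays in the resolvent set for complex $\theta\in B(\theta_0,\rho)$.

Let $E_i(\theta)$ be the eigenvalues inside the circle. Their symmetric polynomials are holomorphic. Construct $Q'$ and $E_j'(\theta)$ in the same way for $H(\theta+a)$. If either list is empty, (7) shows that the cell contributes nothing.

In each case we will find $F$, holomorphic on $B(\theta_0,\rho/2)$ with $|F|\le1$, such that:

- **(α)** $|F|\ge e^{-CD^2L_{k-1}}$ at some real point of $B(\theta_0,\rho/3)$;
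- **(β)** $|F|\le Ce^{-\sqrt R}$ at almost every phase contributed by the cell.

Since $D^2L_{k-1}\le R^{3/20}$, Cartan's estimate then bounds the contribution by $e^{-R^{1/3}}$. Summing over the cells gives at most $\eta_k$.

**Case 1: $m$ does not exist, or $|m|>3R$.** It suffices to treat $\mathcal D_k(a)$. Take
$$F=\prod_{i,j}(E_i-E_j').$$
Property (β) follows from (7).

For $n'\in Q$ and $n''\in Q'$, the shift $a+A(n''-n')$ satisfies the hypothesis of (i) at level $k-1$. As $L_k^C\eta_{k-1}\ll\rho^b$, some real $\theta'\in B(\theta_0,\rho/4)$ satisfies
$$\theta'+An'\notin\mathcal D_{k-1}(a+A(n''-n'))\quad\text{for all such }n',n''.$$
At $\theta'$, every $|E_i-E_j'|$ is at least $\delta_{k-1}/2$. Otherwise (8) would make both eigenvectors $(k-1)$-modes at the energy $E_i\in I_{k-1}$, and the sites of their largest entries would contradict the choice of $\theta'$. This gives (α).

**Case 2: $|m|\le R/4$.** Both $0$ and $m$ lie in $Q$.

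In (i), write $a=Am+x$ modulo $\mathbb Z^b$. Then $\delta_{k-1}^2\le|x|<\delta_{k-2}^2$. Choose a positive integer $p$ such that $x'=px$ has $\delta_{k-2}^2\le|x'|\le2\delta_{k-2}^2$. In (ii) and (iii), put $x'=\delta_{k-2}^2e_1$.

The shifts $x'+A(n''-n')$, for $n',n''\in Q$, satisfy the hypothesis of (i) at level $k-1$. Also $L_k^C\eta_{k-2}\ll\rho^b$, and $\mathcal M_{k-2}(0)$ is empty. So some real $\theta'\in B(\theta_0,\rho/4)$ satisfies
$$\theta'+An'\notin\mathcal M_{k-2}(n''-n')\cup\mathcal D_{k-1}(x'+A(n''-n'))\quad\text{for all }n',n''\in Q.$$
Two orthonormal vectors on $Q$ have a $2\times2$ minor of modulus at least $1/|Q|$. Hence (8) gives, as in Case 1,
$$|E_i(\theta')-E_j(\theta')|\ge\tfrac12\delta_{k-2}\quad(i\ne j),\tag{9}$$
$$|E_i(\theta'+x')-E_j(\theta')|\ge\tfrac12\delta_{k-1}\quad(\text{all }i,j).\tag{10}$$
By (9), the individual $E_i$ are holomorphic and $\delta_{k-2}/4$-separated on $B'=B(\theta',c\delta_{k-2})$.

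*For (ii),* take $F=\prod_{i\ne j}(E_i-E_j)$. Then (9) gives (α). For a contributed phase, the matrix with columns $1_Qu,1_Qv$ has least singular value at least $1/L_{k+3}$. By (7) and the spectral theorem, two eigenvalues lie within $e^{-\sqrt R}$ of $E$. This gives (β).

*For (i),* take
$$F(\theta)=\prod_{i,j}\big(E_i(\theta+x)-E_j(\theta)\big).$$
A mode at $\theta+a$ that is large at $0$ translates to a mode at $\theta+x$ that is large at $m$. So (7) gives (β).

Put $g_i=E_i(\cdot+x)-E_i$. Telescoping (10) along the points $\theta'+lx$, $0\le l<p$, shows that $|g_i|\ge\delta_{k-1}/(2p)\ge\delta_{k-1}^3$ at one of them.

Apply Cartan's estimate to each $g_i$ on a concentric ball in $B'$ of comparable radius, with $\lambda=CD$. The exceptional sets together have relative measure less than 1. Hence there is one real point at which
$$|g_i|\ge e^{-CDL_{k-1}}\quad\text{for all }i.\tag{11}$$
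At that point the factors with $i\ne j$ have modulus at least $\delta_{k-2}/8$. This proves (α).

*For (iii),* let $\chi(E,\theta)=\prod_j(E-E_j(\theta))$ and take
$$F(\theta)=\prod_i c\rho\,(\partial\chi)(E_i(\theta),\theta).$$
This function is holomorphic by symmetry, and Cauchy's estimate bounds each factor by 1. Where the eigenvalues are simple, the $i$-th factor equals $-c\rho\,\partial E_i\prod_{j\ne i}(E_i-E_j)$.

By (10) and the mean value theorem, each $g_i=\partial E_i$ has modulus at least $\delta_{k-1}$ somewhere on $[\theta',\theta'+x']$. These functions are bounded by $C$ on the ball of half the radius of $B'$. So (11) holds again, and (α) follows.

The $E_i$ are simple at almost every real phase, by (9). Suppose such a phase is contributed by $\psi$, with eigenvalue $E$. By (7), some $E_i$ lies within $e^{-\sqrt R}$ of $E$. If two do, (β) follows.

If only one does, then (7) and the decay of $\psi$ put $\psi$ within $Ce^{-\sqrt R}$ of a corresponding unit eigenvector $\psi_i$. Therefore
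$$|\partial E_i|=|\langle\psi_i,\partial H\,\psi_i\rangle|\le Ce^{-\sqrt R},$$
and (β) follows again. ∎

## 7. Proofs of the theorems

### Theorems B and C

Call a site *$k$-singular* if it is not $k$-good for $\mathbb Z^d$. By Proposition 5 and Lemma 4, for $k\ge4$ such a site has a normalized $(k-1)$-mode supported within distance $L_k$ of it.

Let $\mathcal N_k$ be the union of the sets $\mathcal D_{k-1}(A(n'-n))-An$ over $n,n'\in\Lambda_{2L_{k+2}}$ with $|n-n'|>L_{k-1}$. Proposition 7(i) gives $|\mathcal N_k|\le e^{-L_{k-2}}$. Looking at the largest entries of the modes, we obtain:

**(∗)** If $\theta\notin\mathcal N_k$ and $E\in I$, the $k$-singular sites in $\Lambda_{L_{k+2}}$ form a set of diameter at most $3L_k$.

*Proof of (L1).* Almost every $\theta$ avoids $\mathcal N_k$ for all large $k$. Let $u\ne0$ be a polynomially bounded solution of $H(\theta)u=Eu$, with $E\in I$.

Choose $n_0$ maximizing $e^{-\gamma|n|}|u(n)|$. Then $u^*(n_0)=|u(n_0)|$ at every level, so $n_0$ is $k$-singular for all $k$. By (∗) and (2), for large $k$ and $L_k^2\le|n|<L_{k+1}^2$,
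$$|u(n)|\le e^{-\gamma|n|/2}.$$
By Shnol's theorem for long-range operators [H], spectrally almost every energy has a polynomially bounded solution. Hence the spectrum in $I$ is pure point.

Two independent eigenvectors with the same eigenvalue have a nonzero minor. This would force $\theta+An\in\mathcal M_k(n')$ for fixed $n,n'$ and all large $k$. By Proposition 7(ii), that happens only on a null set.

*Proof of (L2).* Let $L_k^2\le|n|<L_{k+1}^2$ and $\theta\notin\mathcal N_k$. For each eigenvalue $E\in I$, (∗) shows that some $y\in\{0,n\}$ is at distance at least $|n|/3$ from all $k$-singular sites. By (2),
$$|\psi_E(y)|\le\sum_{|m-y|\ge|n|/3}e^{-\gamma|m-y|}|\psi_E(m)|.$$
Since $\sum_E|\psi_E(m)\psi_E(m')|\le1$ for all $m,m'$, the integral in (L2) is at most $Ce^{-\gamma|n|/4}+|\mathcal N_k|\le Ce^{-|n|^c}$.

*Proof of (L3).* The sets $\mathcal Z_k$ increase with $k$, so by Proposition 7(iii) they are all null. Let $Z\subset I$ be a compact null set.

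Consider the triples $(\theta,E,\psi)$ with $E\in Z$, $H(\theta)\psi=E\psi$, $\|\psi\|=1$ and
$$|\psi(n)|\le Ne^{-\gamma|n|/2},\qquad |\langle\psi,\partial H(\theta)\psi\rangle|\ge1/N.$$
For each integer $N$ they form a compact set. Any two triples satisfy
$$(E'-E)\langle\psi',\psi\rangle=\langle\psi',(H(\theta')-H(\theta))\psi\rangle.$$
In a small neighborhood of a given triple, this yields $|E'-E|\ge|\theta'-\theta|/(2N)$ whenever $\theta'-\theta$ is parallel to $e_1$.

So on each line parallel to $e_1$, the phases from this neighborhood form a Lipschitz image of a subset of $Z$. They therefore have measure zero. Now use compactness and Fubini, and take the union over $N$. It follows that almost no $\theta$ has an eigenvalue in $Z$. By (L1), $\nu_0(Z)=0$. ∎

### Condition (T) for trigonometric polynomials

By the Ax–Lindemann theorem [A], the Zariski closure of the image of an irreducible curve under $z\mapsto(e^{2\pi iz_p})_p$ is a coset of a positive-dimensional subtorus. Thus, if a trigonometric polynomial fails (T) at a real $\theta$, it is constant on $\theta+\mathbb R\xi$ for some nonzero $\xi\in\mathbb Z^b$.

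Consider polynomials with Fourier support in $[-N,N]^b$. For given $\theta$ and $\xi$, constancy on this line imposes at least $2N$ independent real linear conditions on the coefficients. If $2N>b$, almost every such polynomial therefore satisfies (T) at all energies.

Now let $V=\sum_p2c_p\cos2\pi\theta_p$. Constancy on the line requires the terms with each common nonzero value of $|\xi_p|$ to cancel. This is impossible when $c_p>c_1+\dots+c_{p-1}$ for all $p$. When all $c_p=1$, at least two terms must cancel, so the constant value has modulus at most $2b-4$.

### Theorem A

We use Aubry duality. Let $V$ be the cosine sum above and $T(m,n)=\widehat U(m-n)$, rescaling $\varepsilon$ to meet the bound on $T$. Theorem C applies in part 1, and Theorem B applies to the energy ranges in part 2. Let $I$ be an interval on which $H$ is localized.

For $u\in\ell^1(\mathbb Z^d)$ put
$$(\Phi_{\theta,x}u)(m)=\sum_nu(n)e^{2\pi i(n\cdot x+m\cdot(\theta+An))}.$$
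Direct computation gives $\widehat H(x)\Phi_{\theta,x}=\Phi_{\theta,x}H(\theta)$ and $\int\Phi_{\theta,x}\delta_0\,d\theta=\delta_0$, where $\delta_n$ now denotes the unit vector at $n$.

Let $\mu_x$ be the spectral measure of $\widehat H(x)$ at $\delta_0$, and set
$$\nu_n=\int\langle\delta_n,1_{(\cdot)}(H(\theta))\delta_0\rangle\,d\theta.$$
For polynomials $\varphi$, the two identities show that the continuous function $x\mapsto\int\varphi\,d\mu_x$ has Fourier coefficients $\int\varphi\,d\nu_n$. Uniform approximation extends this to continuous $\varphi$.

By (L2), $\sum_n|\nu_n|(I)<\infty$. So for $\varphi$ supported in $I$, the Fourier series converges absolutely and equals the function at every point. Consequently, for **every** $x$,
$$\mu_x=\sum_ne^{2\pi in\cdot x}\nu_n\qquad\text{on the interior of }I,$$
with convergence in total variation.

Cauchy–Schwarz and covariance give $|\nu_n|\le\nu_0$. By (L3), $\mu_x$ is absolutely continuous on the interior of $I$. The spectral measure at any other site $m$ is $\mu_{x+A^Tm}$, so it is absolutely continuous there too. This proves Theorem A. ∎
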